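\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\epsilon}

\title[Potentials can destroy observability]{Smooth potentials can destroy Schr\"odinger observability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that exact observability of the Schr\"odinger equation from an open set can be lost when a smooth, real, time-independent potential is added to the Laplacian. This happens on closed manifolds and in convex Euclidean domains of every dimension at least three. In a circular cylinder we find a set, filling almost all the volume, that observes the free equation in every positive time and the perturbed equation in no time. On a homogeneous four-manifold the potential also destroys observability with loss of derivatives and polynomial decay of damped waves. On the closed manifolds, observability is obtained from the arithmetic of the spectrum, with a last step as in the dilation method of Kleinhenz and Wang.
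\end{abstract}

\maketitle

\section{Introduction}
\subsection{Introduction}
Let $X$ be a closed Riemannian manifold or a bounded Euclidean domain. Let $\Delta\ge0$ be its Laplacian, with the Dirichlet condition if there is a boundary. For real $V\in C^\infty(\overline X)$, put $P=\Delta+V$. We say that $P$ is \emph{observable from the open set $\omega$ in time $T$} if
\begin{equation}\label{obs}
\|u\|^2\le C\int_0^T\|\one_\omega e^{itP}u\|^2\,dt,\qquad u\in L^2(X).
\end{equation}
We say it is \emph{observable from $\omega$} if this holds for some $T$. By \cite{BZ04,Mil05}, the latter is equivalent to a control estimate
\begin{equation}\label{control}
\|u\|\le M\|(P-E)u\|+C\|\one_\omega u\|,\qquad E\in\R,\ u\in\operatorname{Dom}P.
\end{equation}
Throughout, $\T=\R/2\pi\Z$, $D=-i\partial$, $\Db$ is the unit disc, and unmarked norms are $L^2$-norms.

The geometric control condition is sufficient for observability \cite{Leb92} but not necessary \cite{Jaf90}. Finding a necessary and sufficient condition is a well-known open problem: see the introduction of \cite{Lau14}. We settle the part of it that asks whether lower order terms can be ignored, so that the condition would involve only the metric and $\omega$.

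\begin{question}
If $\Delta$ is observable from $\omega$, is $\Delta+V$ observable from $\omega$ for every smooth real $V$?
\end{question}

We have not seen this posed as a formal conjecture. It has been studied one geometry at a time, and to our knowledge the answer has always been yes. If \eqref{control} holds with $M\to0$ as $E\to\infty$, a bounded potential is absorbed at high frequency, and elliptic unique continuation handles the rest. This covers geometric control and negatively curved surfaces \cite{DJN22,BZh25b}; see \cite{WZZ26} for rough potentials on hyperbolic surfaces. On flat tori and in the disc, $M$ need not tend to zero. There the positive answer is the subject of \cite{BZ12,BBZ13,AM14,BZh25a} and of \cite{ALM16}.

\subsection{Main results}
The answer in general is no.

\begin{theorem}[Closed manifolds]\label{thmclosed}
There are a real-analytic metric on $\Sp^2\times\T$, an open set $\omega$ and a smooth real function $V$ such that $\Delta$ is observable from $\omega$ and $\Delta+V$ is not.
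\end{theorem}

We know of two related results. Le Balc'h, Niu and Sun \cite{LNS25} showed that a magnetic potential, which is a first order perturbation, can destroy observability on $\T^2$. Maci\`a and Rivi\`ere \cite{MR19} showed that a potential on the sphere can change the observability of eigenfunctions, while \eqref{obs} continues to fail. Neither gives a zeroth order perturbation that changes \eqref{obs}.

With one more dimension the failure is of infinite order.

\begin{theorem}[Failure to infinite order]\label{thminfinite}
There are a homogeneous metric on $\Sp^3\times\T$, an open set $\omega$ and a smooth real function $V$ with the following properties:
\begin{enumerate}
\item $\Delta$ is observable from $\omega$.
\item For every $j\ge1$ and all large integers $N$ there is a smooth $u_N$ with
\[
\|u_N\|=1,\qquad u_N|_\omega=0,\qquad \|(\Delta+V-4N(N+1))u_N\|\le C_jN^{-j}.
\]
\end{enumerate}
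\end{theorem}

The next result shows that the answer stays negative for flat metrics, and even if observability is assumed in arbitrarily short time.

\begin{theorem}[Euclidean cylinder]\label{thmcylinder}
Let $\Omega=\Db\times(0,\pi)\subset\R^3$ and $\delta>0$. There are an open set $\omega\subset\Omega$ with $|\Omega\setminus\omega|<\delta$ and a real $V\in C^\infty(\R^3)$ such that $\Delta$ is observable from $\omega$ in every time $T>0$, and $\Delta+V$ is observable from $\omega$ in no time.
\end{theorem}

All three examples contain a two-parameter family of closed rays. Near it, a potential competes with an effective second order operator $A$ on a two-torus. Such operators were identified by Anantharaman, Fermanian-Kammerer and Maci\`a \cite{AFM15}, who related observability to unique continuation for them; see also Wunsch \cite{Wun12}. On flat tori and in the disc they are elliptic. We arrange for $A$ to be a \emph{wave} operator. A solution of $(A+W)U=0$ can then vanish on prescribed characteristic rectangles. The remaining task is to prove that the free equation is nevertheless observed from those rectangles.

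On the closed manifolds we do this with the arithmetic of the spectrum, transferring a control estimate in the last step as in the dilation method of Kleinhenz and Wang \cite[Theorem 3 and \S3.6]{KW23}, which extends \cite[Theorem 3.5]{Mil12}. That method carries control estimates between $P$ and $f(P)$. It compares $f(s)-f(E)$ with $s-E$ by the mean value theorem, and treats the spectrum away from $E$ elliptically. In \cite{KW23} the function $f$ is increasing. We take $f(s)=e^{2\pi is}$, so that $f(P)$ does not see any commuting summand of $P$ with integer spectrum.

\begin{theorem}[Periodic dilation]\label{thmdilate}
Let $Y$ be a closed manifold with a smooth density, and let $p$ be an odd prime. Let $P$ be self-adjoint on $L^2(Y\times\T_y)$ with
\[
e^{2\pi iP}=e^{2\pi iD_y^2/p}.
\]
Assume that the open set $\omega$ contains an arc of length $4\pi/p$ of almost every circle $\{q\}\times\T$. Then \eqref{control} holds with constants depending only on $p$.
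\end{theorem}

The spectrum of the cylinder has no such arithmetic structure. There we prove the control estimate by another argument, based on escape functions and the zeros of Bessel functions.

For fixed $\omega$ the potential cannot be small, since \eqref{control} survives perturbations with $\|V\|_\infty<1/M$. We do not decide the question in dimension two.

Section \ref{s2} draws consequences for control and stabilisation. Section \ref{s3} contains the proofs of the four theorems.

\section{Applications}\label{s2}
In \S\ref{s2-1} we pass to all dimensions $d\ge3$ and to exact controllability. In \S\ref{s2-2} and \S\ref{s2-3} we apply Theorem \ref{thminfinite} to weak observability and to damped waves.

\subsection{Exact controllability}\label{s2-1}
Consider the equation $(i\partial_t+P)u=\one_\omega f$. It is exactly controllable in time $T$ if any two states in $L^2(X)$ can be joined by a solution with $f\in L^2((0,T)\times X)$. By duality this is equivalent to \eqref{obs}: see \cite{Lau14}.

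\begin{proposition}
Let $d\ge3$. There are a closed $d$-manifold and a bounded convex domain in $\R^d$, each with an open subset $\omega$ and a smooth real potential $V$, for which the free equation is exactly controllable from $\omega$ in some time and the equation with potential $V$ in no time. In the Euclidean case the free equation is controllable in every time.
\end{proposition}
\begin{proof}
Take the product of the manifold in Theorem \ref{thmclosed} with $Z=\T^{d-3}$, or of the domain in Theorem \ref{thmcylinder} with $Z=(0,1)^{d-3}$. The unitary group $e^{it\Delta_Z}$ commutes with $P$ and with $\one_{\omega\times Z}$. Hence $P+\Delta_Z$ is observable from $\omega\times Z$ in time $T$ exactly when $P$ is observable from $\omega$ in time $T$.
\end{proof}

\subsection{Observability with loss of derivatives}\label{s2-2}
When \eqref{obs} fails, one may hope to keep it with a weaker norm on the left. A potential can destroy this too.

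\begin{proposition}
In the setting of Theorem \ref{thminfinite}, there are no $s,T,C>0$ such that
\[
\|u\|_{H^{-s}}^2\le C\int_0^T\|\one_\omega e^{it(\Delta+V)}u\|^2\,dt\qquad\text{for all }u\in L^2.
\]
\end{proposition}
\begin{proof}
Take $j>s$. At least half of the spectral mass of $u_N$ lies within distance $1$ of $4N(N+1)$, so $\|u_N\|_{H^{-s}}\ge cN^{-s}$. By \eqref{duhamel} below, the right side is $O(N^{-2j})$.
\end{proof}

\subsection{Damped Klein--Gordon equations}\label{s2-3}
For smooth $V>0$, the equation $(\partial_t^2+\Delta+V+\one_\omega\partial_t)u=0$ is solved by the semigroup generated by
\[
\Ac_V=\begin{pmatrix}0&1\\-\Delta-V&-\one_\omega\end{pmatrix}:\ \Dc=H^2\times H^1\to\Hc=H^1\times L^2.
\]
It is a contraction semigroup in the energy norm. Anantharaman and L\'eautaud \cite[Theorem 2.3]{AL14} proved that observability of $\Delta+V$ from $\omega$ implies $\|e^{t\Ac_V}\|_{\Dc\to\Hc}\le C\langle t\rangle^{-1/2}$. See \cite[\S2.1]{KW23} for unbounded damping. Making the mass variable can remove all polynomial decay.

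\begin{proposition}
Take the manifold and the set $\omega$ of Theorem \ref{thminfinite}.
\begin{enumerate}
\item If $V$ is a positive constant, then $\|e^{t\Ac_V}\|_{\Dc\to\Hc}\le C\langle t\rangle^{-1/2}$.
\item There is a smooth $V>0$ such that $\|e^{t\Ac_V}\|_{\Dc\to\Hc}\ge c_\delta\langle t\rangle^{-\delta}$ for every $\delta>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Adding a constant does not affect observability, which gives (1). For (2), add a constant $C_0$ to the potential of Theorem \ref{thminfinite} to make it positive. Put $\lambda^2=4N(N+1)+C_0$ and $\mathbf u=(u_N,i\lambda u_N)$. Since $u_N$ vanishes on $\omega$,
\[
\|\mathbf u\|_\Hc\ge N,\qquad\|\mathbf u\|_\Dc\le CN^2,\qquad\|(\Ac_V-i\lambda)\mathbf u\|_\Hc\le C_jN^{-j}.
\]
Duhamel's formula gives $\|e^{t\Ac_V}\mathbf u\|_\Hc\ge N-C_j$ for $0\le t\le N^j$. Choose $N$ to be a large multiple of $\lceil\langle t\rangle^{1/j}\rceil$. This gives the lower bound $c_j\langle t\rangle^{-1/j}$, and $j$ is arbitrary.
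\end{proof}

\section{Proofs of main theorems}\label{s3}
In \S\ref{s3-1} we construct solutions of the effective wave equation and turn them into quasimodes. Theorems \ref{thmdilate}, \ref{thmclosed}, \ref{thminfinite} and \ref{thmcylinder} are then proved in \S\S\ref{s3-2}--\ref{s3-5}, in that order.

\subsection{Preliminaries}\label{s3-1}
We use the following form of the results of \cite{BZ04,Mil05}.

\begin{lemma}[Control and observability]\label{lemobs}
Let $P$ be self-adjoint on a closed subspace of $L^2(X)$.
\begin{enumerate}
\item If \eqref{control} holds on that subspace, so does \eqref{obs}, for every $T>\pi M$.
\item If there are unit vectors $u_n$ and real $E_n$ with $\|(P-E_n)u_n\|+\|\one_\omega u_n\|\to0$, then \eqref{obs} fails for every $T$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let $u\in\operatorname{Dom}P$, $\chi=\one_{[0,T]}\sin(\pi t/T)$ and $v=\chi e^{itP}u$. Then $(D_t-P)v=-i\chi'e^{itP}u$. Apply \eqref{control} to the Fourier transform $\hat v(E)$ and take $L^2$-norms in $E$:
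\[
\|\chi\|\,\|u\|\le M\|\chi'\|\,\|u\|+C\|\one_\omega v\|_{L^2(\R\times X)}.
\]
Since $\|\chi'\|=\pi T^{-1}\|\chi\|$, the first term on the right is absorbed. Part (2) follows from
\begin{equation}\label{duhamel}
\|\one_\omega e^{itP}u\|\le\|\one_\omega u\|+|t|\,\|(P-E)u\|.\qedhere
\end{equation}
\end{proof}

Let $A$ be a nonzero real multiple of $\partial_a\partial_b$ on a flat two-torus, where $a,b$ are linear coordinates on the covering plane. A \emph{null rectangle} is a set $\{|a-a_0|\le l,\ |b-b_0|\le l'\}$, with $l,l'>0$, that projects injectively to the torus. In the next lemma the potential is defined as a quotient. This is the usual device in counterexamples to unique continuation, as in \cite{AB95}.

\begin{lemma}[Solutions vanishing on null rectangles]\label{lemnull}
Let $R$ be the union of finitely many disjoint null rectangles $R_j$.
\begin{enumerate}
\item There are smooth real $U,W$ such that $(A+W)U=0$, $U=0$ on $R$, $U>0$ off $R$, and $W=0$ near $R$.
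\item Suppose the torus is $(\R/\pi\Z)_\phi\times\T_y$ and $A=D_y^2-D_\phi^2$. Suppose the $R_j$ are squares $\{|\phi-\phi_j|+|y-y_j|\le l_j\}$ that are permuted by $y\mapsto-y$. Then there are smooth real $U\not\equiv0$ and $W$ such that $(A+W)U=0$, $U=0$ on $R$, $U$ is odd in $y$ and $W$ is even in $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Near $R_j$ put $U_j=F(a)+G(b)$. Here $F,G\ge0$ are smooth and vanish exactly on the two intervals that define $R_j$. Then $AU_j=0$, and $U_j$ vanishes exactly on $R_j$. Choose cutoffs $0\le\chi_j\le1$, equal to $1$ near $R_j$ and supported in small disjoint neighbourhoods of the $R_j$. Put
\[
U=\sum_j\chi_jU_j+1-\sum_j\chi_j.
\]
Then $U>0$ off $R$ and $AU=0$ near $R$. So $W=-AU/U$, extended by zero to $R$, is smooth.

2. For (2), we first find local solutions $U_j$ such that $U_j/\sin y$ is smooth, nonnegative, and zero exactly on $R_j$. If $R_j$ misses $\{\sin y=0\}$, use the function of Step 1 with a suitable sign. If $R_j$ meets $\{y=0\}$, it meets its mirror image and so equals it. Then $y_j=0$, and we take
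\[
U_j=F(\phi-\phi_j+y)-F(\phi-\phi_j-y)=y\int_{-1}^1F'(\phi-\phi_j+\tau y)\,d\tau,
\]
where $F'\ge0$ vanishes exactly on $[-l_j,l_j]$. If $R_j$ meets $\{y=\pi\}$, replace $y$ by $\pi-y$ in this formula.

Let $\tilde U$ be the even part in $y$ of $\sum\chi_jU_j/\sin y+1-\sum\chi_j$, and put $U=\tilde U\sin y$. Then $\tilde U=0$ on $R$, $\tilde U>0$ off $R$, and $AU=0$ near $R$. Since $AU$ is odd in $y$, the quotient $AU/\sin y$ is smooth and even. Take $W=-(AU/\sin y)/\tilde U$.
\end{proof}

We now lift such solutions to quasimodes by averaging along closed rays, in the spirit of Weinstein \cite{Wei77}. There are two cases. In both, $(r,\phi)\in(0,\ell)\times\T$ are geodesic polar coordinates on the first factor, and $X$ carries the product measure.
\begin{align*}
\text{(S)}\quad&X=\Sp^2\times\T,&&\ell=\pi,&&P=\Delta_{\Sp^2}+A,&&A=D_\phi D_y+\alpha D_y^2,\ \ \alpha>\tfrac14;\\
\text{(C)}\quad&X=\Db\times\T,&&\ell=1,&&P=\Delta,&&A=D_y^2-D_\phi^2.
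\end{align*}

\begin{lemma}[Averaging]\label{lemaverage}
Let $U\not\equiv0$ and $W$ be smooth real functions on $\T^2$, $\pi$-periodic in $\phi$, with $(A+W)U=0$. Assume $U=0$ on an open set $\Oc$. Let $\chi\in C_c^\infty(0,\ell)$ be real with mean value $1$, and put $V=\chi(r)W(\phi,y)$. Then $P+V$ is not observable from $\omega=(0,\ell)\times\Oc$. In case \textup{(C)}, if $U$ is odd and $W$ is even in $y$, observability already fails on functions odd in $y$.
\end{lemma}
\begin{proof}
1. Conjugate by $\sqrt{\sin r}$ in case (S) and by $\sqrt r$ in case (C). On the Fourier mode $e^{i(m\phi+ky)}$, with $d=(m,k)$, the operator $P$ acts as a self-adjoint operator $P_d$ on $L^2(0,\ell)$ with simple spectrum, and $A$ acts as a number $A(d)$. Put
\[
\text{(S)}\ \ \kappa_n=n+\tfrac12,\ E_n=n(n+1);\qquad
\text{(C)}\ \ \kappa_n=(n-\tfrac14)\pi,\ E_n=\kappa_n^2+\tfrac14,
\]
and let $e_n=\sqrt{2/\ell}\,\cos(\kappa_nr-\pi/4)$. Fix $d$ with $m$ even. We claim that, as $n\to\infty$, the operator $P_d$ has an eigenvalue $E_n+A(d)+o(1)$ whose distance to the other eigenvalues tends to infinity, with a normalised eigenfunction $e_{n,d}$ such that $\|e_{n,d}-e_n\|\to0$.

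This follows from classical asymptotics \cite[Chapters 10 and 14]{NIST}. In case (S) the eigenvalues are exactly $n(n+1)+A(d)$, $n\ge|m|$. By Laplace's formula for associated Legendre functions, the normalised eigenfunction is $\pm e_n+o(1)$ locally uniformly in $(0,\pi)$. Convergence in $L^2$ follows because both norms tend to $1$ and $e_n$ is bounded. In case (C), McMahon's expansion shows that the positive zero of $J_{m}$ with index $n-|m|/2$ is
\[
\kappa=\kappa_n-\frac{4m^2-1}{8\kappa_n}+O(n^{-3}).
\]
Hence $\kappa^2+k^2=E_n+k^2-m^2+o(1)$. The eigenfunction is a multiple of
\[
\sqrt{\pi\kappa r/2}\,J_m(\kappa r)=(-1)^{m/2}\cos(\kappa r-\pi/4)+O\big((1+\kappa r)^{-1}\big).
\]

2. Let $F=WU=-AU$. Let $U^L$ and $F^L=-AU^L$ be the partial Fourier sums over $|d|\le L$. Only even $m$ occur in them. For fixed $L$ put
\[
v_n=\sum_{|d|\le L}\hat U(d)\,e_{n,d}(r)\,e^{i(m\phi+ky)}.
\]
By Step 1, in $L^2$ we have $v_n=e_nU^L+o(1)$ and
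\[
(P+V-E_n)v_n=(\chi-1)e_nF^L+\chi e_n(WU^L-F^L)+o(1).
\]
Since $\chi-1$ has mean zero, the Riemann--Lebesgue lemma gives $\langle(\chi-1)e_n,e_{n,d}\rangle\to0$. On the orthogonal complement of $e_{n,d}$, the inverse of $P_d-E_n$ has norm $o(1)$. Solving mode by mode, we find $w_n=o(1)$ with $(P-E_n)w_n=(\chi-1)e_nF^L+o(1)$.

3. The functions $u_n=v_n-w_n$ satisfy $\|u_n\|\to\|U^L\|$ and
\[
\limsup_{n\to\infty}\big(\|(P+V-E_n)u_n\|+\|\one_\omega u_n\|\big)\le C\|WU^L-F^L\|+\|U^L-U\|.
\]
The right side tends to zero as $L\to\infty$, so Lemma \ref{lemobs}(2) applies to a diagonal sequence. In case (C) we have $P_{(m,k)}=P_{(m,-k)}$, so $u_n$ is odd in $y$ when $U$ is.
\end{proof}

\subsection{Theorem \ref{thmdilate}: periodic dilation}\label{s3-2}
\begin{proof}[Proof of Theorem \ref{thmdilate}]
1. Let $f(s)=e^{2\pi is}$ and $\tau=2\pi/p$. The spectrum of $f(P)$ consists of $p$-th roots of unity. Let $v$ lie in one eigenspace. All frequencies $k$ of $v$ in the variable $y$ have the same square modulo $p$. As $p$ is prime, they satisfy $k\equiv\pm k_0$ for a single $k_0$. Therefore
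\[
v(q,y+\tau)=2\cos(k_0\tau)\,v(q,y)-v(q,y-\tau).
\]
Starting from an arc of length $2\tau$, this recurrence covers the circle in fewer than $p$ steps. Integrating in $q$ gives $\|v\|\le3^p\|\one_\omega v\|$.

2. Given $E\in\R$, let $\Pi$ be the spectral projector of $f(P)$ at a $p$-th root of unity nearest to $f(E)$. The other roots are at distance at least $2/p$ from $f(E)$. Hence $\|(1-\Pi)u\|\le\frac p2\|(f(P)-f(E))u\|$. Applying Step 1 to $\Pi u$, we obtain the control estimate for $f(P)$:
\[
\|u\|\le\tfrac p2(1+3^p)\|(f(P)-f(E))u\|+3^p\|\one_\omega u\|.
\]

3. Since $|f(s)-f(E)|\le2\pi|s-E|$, the spectral theorem turns this into \eqref{control}, with $M=\pi p(1+3^p)$.
\end{proof}

\subsection{Theorem \ref{thmclosed}: closed manifolds}\label{s3-3}
We first fix a pair of rectangles, to be used here and in \S\ref{s3-4}. Let $\alpha=4\nu+\frac17$ with $\nu$ a positive integer. On $\T^2_{x,y}$ consider
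\begin{equation}\label{Adef}
A=2D_xD_y+\alpha D_y^2=-2\partial_a\partial_b,\qquad a=x,\quad b=y-\tfrac\alpha2x.
\end{equation}
Define the null rectangles
\[
R_0=\{|a|\le2,\ |b|\le1\},\qquad R_1=\{(x+\pi,y+\pi):(x,y)\in R_0\}.
\]
The function $y-2\nu x$ is well defined modulo $2\pi$. It is within $8/7$ of $0$ on $R_0$ and within $8/7$ of $\pi$ on $R_1$, so the rectangles are disjoint. Let $R=R_0\cup R_1$, and let $\Oc$ be its interior. Every circle $\{x\}\times\T$ has an arc of length $2>4\pi/7$ in $\Oc$. Let $U,W$ be given by Lemma \ref{lemnull}(1).

\begin{proof}[Proof of Theorem \ref{thmclosed}]
1. On $\Sp^2\times\T$ put
\[
P_0=\Delta_{\Sp^2}+D_\phi D_y+\alpha D_y^2,\qquad\omega=\{0<r<\pi,\ (2\phi,y)\in\Oc\}.
\]
The operators $\Delta_{\Sp^2}$, $D_\phi$ and $D_y$ commute and have integer spectrum. Hence $e^{2\pi iP_0}=e^{2\pi iD_y^2/7}$. By Theorem \ref{thmdilate}, $P_0$ satisfies \eqref{control} with $M$ independent of $\nu$.

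2. The vector field $\partial_\phi$ is analytic on $\Sp^2$ and has length at most $1$. Since $\alpha>\frac14$, the principal symbol of $P_0$ is the dual of an analytic Riemannian metric $g$. The volume density of $g$, relative to the product measure, is
\[
\big(\alpha-\tfrac14\sin^2r\big)^{-1/2}=\alpha^{-1/2}w^2,\qquad w=\Big(1-\frac{\sin^2r}{4\alpha}\Big)^{-1/4}.
\]
The operators $w\Delta_gw^{-1}$ and $P_0$ have real coefficients and the same principal symbol, and both are symmetric for the product measure. So they differ by a function. The first one annihilates $w$, and therefore
\[
w\Delta_gw^{-1}=P_0+V_0,\qquad V_0=-w^{-1}\Delta_{\Sp^2}w,\qquad\|V_0\|_\infty=O(\alpha^{-1}).
\]
Fix $\nu$ so large that $M\|V_0\|_\infty\le\frac12$. Then $P_0+V_0$ satisfies \eqref{control} with doubled constants. Multiplication by $w$ commutes with $\one_\omega$, so Lemma \ref{lemobs}(1) shows that $\Delta_g$ is observable from $\omega$.

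3. The substitution $x=2\phi$ turns \eqref{Adef} into the operator $A$ of case (S). By Lemma \ref{lemaverage}, $P_0+\chi(r)W(2\phi,y)$ is not observable from $\omega$. This operator equals $w(\Delta_g+V)w^{-1}$ for the smooth real potential $V=\chi(r)W(2\phi,y)-V_0$.
\end{proof}

\subsection{Theorem \ref{thminfinite}: failure to infinite order}\label{s3-4}
We build Gaussian quasimodes as in \cite{Ral76}, concentrated on a hypersurface $\{s=0\}$. The higher order equations have to be solved by functions that vanish on $R$. We solve them only near $R$, and cancel the error elsewhere with the Taylor coefficients of $V$ in $s$.

\begin{proof}[Proof of Theorem \ref{thminfinite}]
1. Keep $A,R,\Oc,U,W$ from \S\ref{s3-3}, with $\nu=1$. Write the points of $\Sp^3\subset\mathbb C^2$ as
\[
\Big(\sqrt{\tfrac{1+s}2}\,e^{i\phi_1},\ \sqrt{\tfrac{1-s}2}\,e^{i\phi_2}\Big),\qquad-1\le s\le1,
\]
and put $x=\phi_1+\phi_2$. The round measure is a multiple of $ds\,d\phi_1\,d\phi_2$, and
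\[
\Delta_{\Sp^3}=-4\partial_s(1-s^2)\partial_s+\frac{2D_{\phi_1}^2}{1+s}+\frac{2D_{\phi_2}^2}{1-s}.
\]
Define
\[
P=\Delta_{\Sp^3}+(D_{\phi_1}+D_{\phi_2})D_y+\alpha D_y^2,\qquad
\omega=\{|s|>\tfrac12\}\cup\{|s|<1,\ (x,y)\in\Oc\}.
\]
The Hopf field $\partial_{\phi_1}+\partial_{\phi_2}$ has unit length and is $U(2)$-invariant. So the principal symbol of $P$ defines a Riemannian metric invariant under the transitive group $U(2)\times\T$, and its volume is a constant multiple of the product measure. As $P$ is real, symmetric and annihilates constants, it is the Laplacian of this metric. Again $e^{2\pi iP}=e^{2\pi iD_y^2/7}$. Theorem \ref{thmdilate} and Lemma \ref{lemobs}(1) give (1).

2. Let $\e=N^{-1/2}$ and $s=\e t$. On functions $e^{iN(\phi_1-\phi_2)}v(t,x,y)$, the operator $\e^2(P+V-4N(N+1))$ acts on $v$ as
\[
L=4\Big(-\partial_t(1-\e^2t^2)\partial_t+\frac{(t-\e D_x)^2}{1-\e^2t^2}-1\Big)+\e^2(A+V).
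\]
We look for $V$ with Taylor series $\sum_{j\ge0}s^{2j}W_j(x,y)$, where $W_0=W$ and all $W_j$ are real. Formally $L=\sum\e^kL_k$, with
\[
L_0=4(-\partial_t^2+t^2-1),\quad L_1=-8tD_x,\quad L_2=4(\partial_tt^2\partial_t+t^4+D_x^2)+A+W.
\]
The coefficient $W_j$ occurs only in $L_{2j+2}$, as $t^{2j}W_j$.

Let $\gamma=e^{-t^2/2}$. Call $F(x,y)$ \emph{admissible} if it is smooth, real and zero on $R$. Derivatives of admissible functions are admissible. Let $\Fc_k$ be the real span of the functions $(it)^l\gamma F$ with $F$ admissible, $l\ge0$ and $l\equiv k$ modulo $2$. Then $L_k\Fc_{k'}\subset\Fc_{k+k'}$. Put $\Pi v=\int v\gamma\,dt/\int\gamma^2dt$. Expanding in Hermite functions gives
\begin{equation}\label{range}
L_0\Fc_1=\Fc_1,\qquad L_0\Fc_0=\{v\in\Fc_0:\Pi v=0\}.
\end{equation}

3. Let $F$ be admissible. Since $L_0\gamma=0$ and $L_0(t\gamma)=8t\gamma$,
\[
L(\gamma F+\e t\gamma D_xF)=\e^2\gamma\big((A+W)F+(4-8t^2)D_x^2F+(8t^4-12t^2)F\big)+O(\e^3).
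\]
We have $\Pi(t^2\gamma)=\frac12$ and $\Pi(t^4\gamma)=\frac34$, so $\Pi$ annihilates the last two terms of order $\e^2$. By \eqref{range} there is $F_2\in\Fc_0$ such that $\Gamma F=\gamma F+\e t\gamma D_xF+\e^2F_2$ satisfies
\begin{equation}\label{Gamma}
L\,\Gamma F=\e^2\gamma\,(A+W)F+O(\e^3).
\end{equation}

4. We construct inductively $W_j$ and finite sums $v^{(j)}=\sum\e^kv_k$, with $v_k\in\Fc_k$ and $v_0=\gamma U$, such that $Lv^{(j)}=O(\e^{2j+3})$ as a formal series. By \eqref{Gamma} we can take $v^{(0)}=\Gamma U$.

Let $j\ge1$. By \eqref{range}, adding to $v^{(j-1)}$ terms in $\e^{2j+1}\Fc_1$ and $\e^{2j+2}\Fc_0$ reduces its error, computed with $W_j=0$, to $\e^{2j+2}\gamma G+O(\e^{2j+3})$ with $G$ admissible. Now add $\e^{2j}\Gamma F$ to the function and $s^{2j}W_j$ to the potential. The error is still $O(\e^{2j+2})$, and $\Pi$ of its leading coefficient is
\begin{equation}\label{solv}
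G+(A+W)F+c_jW_jU,\qquad c_j=\Pi(t^{2j}\gamma)>0.
\end{equation}
Near each rectangle, in null coordinates centred at its centre, put $F=\frac12\int_0^a\int_0^bG$. Extend $F$ to the torus with cutoffs. Then $F$ is admissible, and $AF=-G$ near $R$. As $W=0$ near $R$, the function $G+(A+W)F$ vanishes near $R$. Since $U>0$ off $R$, there is a smooth real $W_j$ that makes \eqref{solv} zero. One more term in $\e^{2j+2}\Fc_0$ then removes the leading coefficient. This defines $v^{(j)}$.

5. By Borel's lemma there is a smooth real $V(s,x,y)$, supported in $|s|<\frac12$, with Taylor series $\sum s^{2j}W_j$. Let $\chi\in C_c^\infty(-\frac12,\frac12)$ equal $1$ near $0$, and put
\[
u_N=\e^{-1/2}\chi(s)\,e^{iN(\phi_1-\phi_2)}\,v^{(j)}(s/\e,x,y).
\]
Then $u_N=0$ on $\omega$, and $\|u_N\|$ has a positive limit. Taylor remainders of size $s^K=\e^Kt^K$ contribute $O(\e^K)$ because of the Gaussian factor. Terms containing derivatives of $\chi$ are exponentially small. Hence $\|(P+V-4N(N+1))u_N\|=O(\e^{2j+1})$. Normalising $u_N$ gives (2).
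\end{proof}

\subsection{Theorem \ref{thmcylinder}: Euclidean cylinder}\label{s3-5}
We work with $P=\Delta$ on $X=\Db\times\T$. Functions on $\Omega$ are identified with functions on $X$ that are odd in $y$.

The observation set comes from a tiling whose edges contain no complete line. Put
\[
a=\tfrac8\pi(\phi+y),\qquad b=\tfrac8\pi(\phi-y).
\]
Tile the $(a,b)$-plane by the unit squares of the integer grid. Around each $(i,j)\in\Z^2$ with $i\equiv3j\pmod 8$, merge the four adjacent squares into one tile. Two such points are at distance at least $2$ in the maximum norm, so the result is a tiling by squares. It is invariant under $8\Z^2$. It is also invariant under $a\leftrightarrow b$, because $3^2\equiv1\pmod8$. Thus it descends to $\T^2_{\phi,y}$, and is invariant under $\phi\mapsto\phi+\pi$ and $y\mapsto-y$.

Let $K_0$ be the union of the boundaries of the tiles. Let $\Oc_\e$ be the set of points at distance more than $\e$ from $K_0$, in the maximum norm of $(a,b)$.

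\begin{lemma}[Escape functions]\label{lemescape}
Let $\e>0$ be small. For each closed quadrant $G\subset\R^2$ there are $c>0$ and a real $\psi\in C^\infty(\T^2)$, $\pi$-periodic in $\phi$, such that
\[
v_1\partial_\phi\psi+v_2\partial_y\psi\ge c|v|\quad\text{on }\T^2\setminus\Oc_{2\e},\qquad v\in G.
\]
\end{lemma}
\begin{proof}
Let $F$ be smooth and $8$-periodic, with $F'=1$ outside $(-\frac12,\frac12)+8\Z$. Put
\[
\psi=F\big(a-3b+\tfrac3{2\pi}\sin2\pi b\big)+C\sin(2\pi a)\sin^2(\pi b).
\]
At a point of $K_0$ with $b\in\Z$, the number $a-3b$ is at distance at least $1$ from $8\Z$. So the first term has $(a,b)$-gradient $(1,0)$ there. At every point of $K_0$ one of $a,b$ is an integer, so the second term has gradient $(2\pi C\sin^2\pi b,0)$. By compactness, $\partial_a\psi>|\partial_b\psi|$ on $K_0$ when $C$ is large. This says that $\partial_\phi\psi>0$ and $\partial_y\psi>0$ on $K_0$, and hence near $K_0$. The functions $\pm\psi(\phi,\pm y)$ serve for the four quadrants.
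\end{proof}

Fix such an $\e$, and put $\omega=(0,1)_r\times\Oc_\e$ and $\omega'=(0,1)_r\times\Oc_{2\e}$. Let $H_\Lambda\subset L^2(X)$ consist of the functions whose frequencies $d=(m,k)$ in $(\phi,y)$ satisfy $|d|>\Lambda$. This subspace reduces $P$.

\begin{proposition}[Control at high tangential frequency]\label{prophigh}
For every $M>0$ there are $\Lambda,C>0$ such that
\[
\|u\|\le M\|(P-E)u\|+C\|\one_{\omega'}u\|,\qquad E\in\R,\ u\in H_\Lambda\cap\operatorname{Dom}P.
\]
\end{proposition}

We use two standard facts about semiclassical measures \cite[Chapter 5]{Zwo12}. Suppose $u_h$ is bounded in $L^2$ and $(h^2\Delta-1)u_h=o(h)$ on a flat open set. Then, over that set, any semiclassical measure $\mu$ of $u_h$ is supported in $|\xi|=1$ and satisfies $\xi\cdot\partial_x\mu=0$. No propagation theorem at the boundary is needed.

\begin{proof}
Suppose the statement fails for some $M$. Then there are $u_n\in H_n$ and $E_n\in\R$ with
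\[
\|u_n\|=1,\qquad\|(P-E_n)u_n\|\le1/M,\qquad\|\one_{\omega'}u_n\|\to0.
\]
Since $P\ge n^2$ on $H_n$, we have $E_n\to\infty$. Put $h=E_n^{-1/2}$ and extend $u_n$ by zero to $\R^2\times\T$. Then $h\nabla u_n$ is bounded in $L^2$. So a subsequence has a semiclassical measure $\mu$ of mass $1$, with $\int|\xi|^2d\mu<\infty$. Write $\xi=(\xi',\eta)\in\R^2\times\R$, and let $\sigma=x_1\xi_2-x_2\xi_1$ be the symbol of $hD_\phi$.

1. We show that $\mu$ has no mass over the axis. We claim that
\begin{equation}\label{axis}
\|v\|_{L^2(r<\delta)}\le o_{\delta\to0}(1)\big(\|v\|+\|(\Delta_\Db-E)v\|\big),
\end{equation}
uniformly in $E\in\R$ and $v\in\operatorname{Dom}\Delta_\Db$. If not, there is a sequence with the bracket equal to $1$ and with a fixed positive mass in shrinking discs. If $E$ is bounded above along a subsequence, that subsequence is bounded in $H^1$ and precompact in $L^2$, which is impossible. If $E\to\infty$, a semiclassical measure of the sequence charges $\{0\}\times\Sp^1$. This contradicts its invariance under the flow, and \eqref{axis} is proved.

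Apply \eqref{axis} to each Fourier coefficient of $u_n$ in $y$, and sum the squares. This gives $\mu(r=0)=0$. Hence $\mu$ is carried by $\{0<r\le1,\ (\phi,y)\notin\Oc_{2\e}\}$.

2. We show that $\sigma=0$ almost everywhere. Let $g\in C_c^\infty(\R^2)$ be real, and put $v_n=g(hD_\phi,hD_y)u_n$. Then $v_n\in\operatorname{Dom}P$ and $(P-E_n)v_n=O(1)$. The semiclassical measure of $v_n$ is $g(\sigma,\eta)^2\mu$. Indeed, off the axis the operator is a Fourier multiplier in cylindrical coordinates, and Step 1 applies to $v_n$ as well. For smooth real $\varphi$, integration by parts gives
\[
\operatorname{Im}\int h\nabla v_n\cdot\nabla\varphi\ \overline{v_n}=h\operatorname{Im}\langle(P-E_n)v_n,\varphi v_n\rangle\to0.
\]
Since $h\nabla v_n$ is bounded in $L^2$, the limit of the left side is $\int g^2\,\xi\cdot\nabla\varphi\,d\mu$. As $g$ is arbitrary,
\begin{equation}\label{current}
\int_{(\sigma,\eta)\in B}\xi\cdot\nabla\varphi\,d\mu=0\qquad\text{for every Borel set }B\subset\R^2.
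\end{equation}
Let $0<\delta<1$. Let $0\le\beta(r)\le1$ be smooth, zero near $0$ and equal to $1$ for $r\ge\delta$. For a quadrant $G$ with escape function $\psi$, take $\varphi=\beta\psi$ and $B=G\cap\{|\sigma|>\delta\}$. Almost every point with $|\sigma|>\delta$ has $r>\delta$, because $|\sigma|\le r$ on the support of $\mu$ over the interior. At such points
\[
\xi\cdot\nabla\varphi=r^{-2}\sigma\,\partial_\phi\psi+\eta\,\partial_y\psi,
\]
which is positive almost everywhere on $\{(\sigma,\eta)\in B\}$. So that set is $\mu$-null. Varying $G$ and $\delta$ gives $\mu(\sigma\ne0)=0$.

3. We show that $\eta=0$ almost everywhere. Take $G\ni(0,1)$ and $B=\{\eta>0\}$ in \eqref{current}:
\[
\int_{\eta>0}\big(\beta\eta\,\partial_y\psi+\psi\,\xi\cdot\nabla\beta\big)\,d\mu=0.
\]
Next test $\xi\cdot\partial_x\mu=0$ against $(1-\beta(r))\psi(\arg\xi',y)$, multiplied by cutoffs in $\xi$ that increase to the indicator of $\{\xi'\ne0,\ \eta>0\}$. Since $\sigma=0$, we have $\arg\xi'=\phi$ modulo $\pi$ almost everywhere on this set. As $\psi$ is $\pi$-periodic, we obtain
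\[
\int_{\xi'\ne0,\ \eta>0}\big((1-\beta)\eta\,\partial_y\psi-\psi\,\xi\cdot\nabla\beta\big)\,d\mu=0.
\]
Add the two identities, noting that $\xi\cdot\nabla\beta=0$ where $\xi'=0$. The terms containing $\nabla\beta$ cancel. Since $\partial_y\psi>0$ almost everywhere, we get $\mu(\eta>0,\ r\ge\delta)=0$. Let $\delta\to0$. The case $\eta<0$ is the same.

4. By Steps 2 and 3, $\|g(hD_\phi,hD_y)u_n\|\to|g(0)|$ for every $g$. So there are $\delta_n\to0$ such that the part of $u_n$ with $|d|>\delta_n/h$ tends to zero. The part with $|P-E_n|>\sqrt n$ tends to zero too. Remove both parts. We still have $\|u_n\|\to1$ and $\|\one_{\omega'}u_n\|\to0$. Now each $u_n(r,\cdot)$ has its frequencies in
\[
\Sigma_n=\big\{d=(m,k):n<|d|\le\delta_n/h,\ \ |\kappa^2+k^2-E_n|\le\sqrt n\text{ for a zero }\kappa>0\text{ of }J_m\big\}.
\]
Fix $\rho>0$. Call distinct $d,d+e\in\Sigma_n$ \emph{neighbours} if $|e|\le\rho$ and $e_1$ is even. We claim that, for large $n$, each connected component of this graph lies on a line.

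Apply stationary phase to $J_m(\kappa)=\frac1{2\pi}\int_\T e^{i(\kappa\sin t-mt)}dt$, uniformly in $|m|\le\kappa/2$. This gives Debye's formula
\[
J_m(\kappa)=\sqrt{2/\pi}\,(\kappa^2-m^2)^{-1/4}\Big(\cos\big(\Phi(\kappa,m)-\tfrac{m\pi}2-\tfrac\pi4\big)+O(\kappa^{-1})\Big),
\]
where
\[
\Phi=\sqrt{\kappa^2-m^2}+m\arcsin\frac m\kappa,\qquad\partial_\kappa\Phi=\sqrt{1-m^2/\kappa^2},\qquad\partial_m\Phi=\arcsin\frac m\kappa.
\]
Let $d,d+e$ be neighbours, with corresponding zeros $\kappa,\kappa'$. All errors below are uniform over such pairs. We have $h\kappa\to1$, $h\kappa'\to1$ and
\begin{equation}\label{window}
\kappa'^2-\kappa^2=-2ke_2+O(\sqrt n).
\end{equation}
In particular $\kappa'-\kappa=o(1)$, and so $\Phi(\kappa',m+e_1)-\Phi(\kappa,m)=o(1)$. Since $e_1$ is even, Debye's formula puts this difference in $\pi\Z+O(h)$. It is therefore $O(h)$. The mean value theorem now gives
\[
(1+o(1))(\kappa'-\kappa)+(1+o(1))\,he_1(m+O(1))=O(h),
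\]
that is, $\kappa'^2-\kappa^2=-2me_1+o(|m|)+O(1)$. Compare with \eqref{window} and use $|d|>n$:
\[
ke_2-me_1=o(|d|).
\]
If this held for two linearly independent integer vectors $e$ of length at most $\rho$, Cramer's rule would give $|d|=o(|d|)$. So all neighbours of $d$ lie on one line through $d$. Neighbouring vertices have the same line, and the claim follows.

5. The escape functions are bounded, so there is $L>0$ such that every straight segment of length $L$ in $\T^2$ meets $\Oc_{2\e}$. Let $q_0=\min(1,\operatorname{dist}(\cdot,\T^2\setminus\Oc_{2\e}))$. By compactness, the averages of $q_0$ over such segments are at least $2c$, for some $c>0$. Choose a real trigonometric polynomial $q$, $\pi$-periodic in $\phi$, with $q_0-c\le q\le q_0$. Apply Step 4 with $\rho$ bounding the frequencies of $q$.

Let $f$ be a function on $\T^2$ with frequencies in $\Sigma_n$. Split $f=\sum f_j$ according to the components of the graph. Cross terms vanish in $\int q|f|^2$. The frequencies of $f_j$ are collinear, so $|f_j|^2$ is invariant under translation in some direction. Averaging $q$ in that direction gives
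\[
\int_{\Oc_{2\e}}|f|^2\ge\int q|f|^2=\sum_j\int q|f_j|^2\ge c\|f\|^2.
\]
Take $f=u_n(r,\cdot)$ and integrate against $r\,dr$. We get $\|\one_{\omega'}u_n\|^2\ge c\|u_n\|^2$, a contradiction.
\end{proof}

The low frequencies are restored by an argument of Haraux \cite{Har89}. It relies on the invariance of $P$ under translations in $(\phi,y)$, which the potential breaks.

\begin{proof}[Proof of Theorem \ref{thmcylinder}]
1. Let $T>0$ and take $M<T/\pi$ in Proposition \ref{prophigh}. By Lemma \ref{lemobs}(1), $P$ is observable on $H_\Lambda$ from $\omega'$ in time $T$. Let $\varrho$ be a smooth probability density on $\T^2$, supported near $0$, and write $\hat\varrho(d)=\int e^{-id\cdot z}\varrho(z)\,dz$. With $D=(D_\phi,D_y)$, put
\[
S=\prod_{|d|\le\Lambda}\big(1-\hat\varrho(D-d)\big).
\]
This operator commutes with $P$ and vanishes on $H_\Lambda^\perp$. It is bounded below on $H_\Lambda$, because $\sup_{d\ne0}|\hat\varrho(d)|<1$. It is convolution with a finite measure. If the support of $\varrho$ is small enough, then $\|\one_{\omega'}Sv\|\le C\|\one_\omega v\|$ for all $v$.

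Write $u=u'+u''$ with $u'\in H_\Lambda$ and $u''\in H_\Lambda^\perp$. Then
\[
\|u'\|^2\le C\|Su\|^2\le C\int_0^T\|\one_{\omega'}Se^{itP}u\|^2dt\le C\int_0^T\|\one_\omega e^{itP}u\|^2dt.
\]
On trigonometric polynomials with $|d|\le\Lambda$, the norms of $L^2(\Oc_\e)$ and $L^2(\T^2)$ are equivalent. Using this for each $r$, we get for every $t$
\[
\|u''\|\le C\|\one_\omega e^{itP}u''\|\le C\|\one_\omega e^{itP}u\|+C\|u'\|.
\]
So $P$ is observable from $\omega$ in time $T$. The set $\omega$ is symmetric in $y$ and does not depend on $T$. Restricting to odd functions, the Dirichlet Laplacian on $\Omega$ is observable from $\omega\cap\Omega$ in every time.

2. On $(\R/\pi\Z)\times\T$, the closure of $\Oc_\e$ is a finite union of disjoint squares as in Lemma \ref{lemnull}(2). Take $U,W$ from that lemma, and let $V=\chi(r)W(\phi,y)\in C^\infty(\R^3)$ be as in Lemma \ref{lemaverage}, case (C). Then $\Delta+V$ on $\Omega$ is not observable from $\omega\cap\Omega$. Finally $K_0$ has measure zero, so $|\Omega\setminus\omega|<\delta$ when $\e$ is small.
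\end{proof}

\end{document}
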